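# The Approximability of Submodular Set Packing and Matchoid Problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** The controller mechanism of Adamczyk and Włodarczyk rounds a fractional solution online. It gives each element one controller per constraint and bounds blocking events with a martingale.

We study an offline question: what is the best polynomial-time ratio for maximizing a submodular function when each item takes part in at most $k$ matroid constraints? The best known ratios were $k/2+o(k)$ for monotone functions and about $0.819k$ for general ones, against a hardness bound of $k/4-o(k)$.

We close both gaps with a $(1/4+\varepsilon)k$-approximation for every non-negative submodular function and all large $k$. This determines the leading constant for submodular $k$-set packing, $k$-dimensional matching, $k$-matroid intersection, $k$-matchoids, and independent sets in $K_{1,k+1}$-free graphs.

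## 1 Introduction

In many selection problems, items compete for resources, each item uses only a few of them, and the value of a selection shows diminishing returns. Contention resolution schemes [4] handle such problems by rounding a fractional solution. The random-order scheme of Adamczyk and Włodarczyk [1] loses only a factor $k+1$ on $k$ matroids, and its analysis passes from linear to submodular objectives at no further rounding cost.

That work concerns what can be done online. It does not ask where the offline approximation threshold lies, and a scheme that rounds every point of the matroid polytopes cannot beat their integrality gap of $k-o(k)$. For linear objectives, Hajiaghayi and Mittal [10] recently located the threshold at $k/4$. This leads to our question:

> *When every item meets many constraints, is a submodular objective any harder to approximate than a linear one?*

We show that, to first order in $k$, it is not.

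### 1.1 Problems, known results, and our contributions

**Matchoids.** A *$k$-matchoid* on $n$ items is a family of matroids $\mathcal M_i$ on ground sets $E_i$, with each item in at most $k$ of the $E_i$. A set $S$ is *feasible* if every $S\cap E_i$ is independent. Special cases include $k$-set packing, $k$-dimensional matching and $k$-matroid intersection. Given independence oracles and a value oracle for a non-negative submodular $f$, we seek a feasible set of maximum value.

For monotone $f$, the greedy algorithm has ratio $k+1$ [9]. On $k$-matroid intersection, Lee, Sviridenko and Vondrák [11] obtained $k+\varepsilon$, and $k+\mathcal O(1)$ without monotonicity. Feldman and Ward [8] improved both to $0.819k+o(k)$. For monotone functions, Ward [14] reached $(k+3)/2+\varepsilon$ on $k$-set packing, and Singer and Thiery [13] reached $k/2+o(k)$ on matroid $k$-parity, which contains $k$-matchoids. The $(1/4+\varepsilon)k$-approximation of [10] is for linear objectives.

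*Our contribution:* We halve the best monotone ratio and drop the monotonicity assumption.

**Theorem 1.1.** *For every $\varepsilon>0$ and $k\ge k_0(\varepsilon)$, there is a randomized algorithm for non-negative submodular maximization over a $k$-matchoid that returns a feasible $S$ with*
$$\mathbb E f(S)\ge \frac{\mathrm{OPT}}{(1/4+\varepsilon)k}.$$
*Its running time is polynomial in $n$ and $k$, with degree depending only on $\varepsilon$.*

For large $k$, approximating unweighted $k$-dimensional matching within $k/(4+\varepsilon)$ is impossible unless $\mathsf{NP}\subseteq\mathsf{BPP}$ [10, Theorem 1.3]. For $k$-matroid intersection it is impossible with polynomially many independence queries [10, Theorem 1.5]. Repetition turns our guarantee into one that holds with high probability, so we obtain the following.

**Corollary 1.2.** *Unless $\mathsf{NP}\subseteq\mathsf{BPP}$, the best randomized polynomial-time ratio for submodular maximization, monotone or not, is $(1/4+o(1))k$ for $k$-dimensional matching, $k$-set packing, $k$-matroid intersection and $k$-matchoids. For the last two, this holds unconditionally in the oracle model.*

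Our $k_0(\varepsilon)$ is very large, and we claim nothing for small $k$. Matroid $k$-parity remains open.

**Claw-free graphs.** A graph is $K_{1,k+1}$-free if no vertex has $k+1$ pairwise non-adjacent neighbors. Its independent sets form a $k$-exchange system. The resulting ratios are $(k+3)/2+\varepsilon$ for monotone objectives [14] and $k+\mathcal O(1)$ for general ones [6]. The hardness of $k$-set packing applies here too.

*Our contribution:* We again match the hardness bound.

**Theorem 1.3.** *Theorem 1.1 also holds for independent sets in $K_{1,k+1}$-free graphs.*

### 1.2 Our techniques

Our scheme resembles the *controller mechanism* of [1], whose terminology we use. Each element receives one controller per constraint and is given up as soon as one of them is blocked, even if it could still be added. Blocking is bounded in each constraint separately, with the help of a martingale, and the bounds are then summed.

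To get below $k$, we accept elements in groups whose blocked neighborhoods overlap. This idea is due to Hajiaghayi and Mittal [10]. So are the quadratic potential, the descent that finds such groups, the use of weight bands, and the revision of the fractional solution when the descent fails. Section 6 proves a variant of their descent.

A submodular objective raises a new difficulty: the members of a group may be redundant with one another or with earlier choices. We therefore choose groups adaptively and test their true marginal value. In [10], groups are instead generated independently of the current state and feasibility is repaired afterwards. To make adaptive choices safe, we prove two properties.

a) If controllers are parallel classes in a suitable contraction, they predict almost all blocking of the fractional solution.

b) If each offered group is accepted only with small probability, most neighborhoods in the unknown optimum continue to contain feasible groups.

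Property (b) is where the martingale enters. We run it for subsets of the optimum, whereas [1] runs its own for single elements. It follows that the descent fails mostly where the optimum has little mass, so a no-regret learner can steer the fractional solution away from those places.

Closing under dense flats is related to the chain decomposition of [7]. Exponential versions of the martingale of [1] appear in [2]. Subsampling to handle non-monotone objectives comes from [3, 5].

### 1.3 Organization of the paper

Section 3 presents the rounding scheme, and Section 4 analyzes its controllers. Section 5 derives Theorem 1.1. The routine that finds groups is deferred to Section 6, and Section 7 treats claw-free graphs.

## 2 Preliminaries

Throughout, $1/\varepsilon\ge 50$ is an integer and $k$ is sufficiently large in terms of $\varepsilon$. Constants in $\mathcal O(\cdot)$ depend only on $\varepsilon$. We write $x(A)=\sum_{e\in A}x_e$.

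### 2.1 Submodular functions

Put $f(A\mid Y)=f(A\cup Y)-f(Y)$.

**Lemma 2.1** ([3, Lemma 2.2]). *If $f$ is non-negative and submodular, and a random set $S$ contains each item with probability at most $p$, then $\mathbb E f(O\cup S)\ge(1-p)f(O)$ for every fixed $O$.*

### 2.2 Matroids

We may assume that every item lies in some matroid. Arguments of the rank function $r_i$ and of $\mathrm{span}_i$ are implicitly intersected with $E_i$. Let
$$\mathcal P=\{x\ge0:\ x(A)\le r_i(A)\text{ for all } i \text{ and } A\subseteq E_i\}.$$
This polytope has a polynomial-time separation oracle [12].

Define the *nullity* $\nu_i(A\mid Y)=|A\cap E_i|-r_i(A\mid Y)$. Adding an element to $A$ or to $Y$ raises it by $0$ or $1$. It is superadditive over disjoint sets $A$.

**Lemma 2.2.** *For a feasible $O$ and any $Y$, there is $D\subseteq O\cap E_i$ with $|D|\le r_i(Y)$ such that $\nu_i(A\mid Y')\le|A\cap D|$ for all $A\subseteq O$ and $Y'\subseteq Y$.*

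*Proof.* Take a maximal subset of $O\cap E_i$ with nullity zero given $Y$, and let $D$ be its complement in $O\cap E_i$. Then $|D|=r_i(O)-r_i(O\mid Y)\le r_i(Y)$. ∎

**Lemma 2.3.** *A matroid whose ground set has nullity $\nu$ has at most $\nu^s$ circuits of size $s$.*

*Proof.* For each independent set, fix a basis containing it. List a circuit one element at a time. A proper part is independent, and some unlisted element of the circuit lies outside its basis. This leaves at most $\nu$ choices at each step. ∎

Given $x\in\mathcal P$, put $\varphi_i(A)=(1+\varepsilon)r_i(A)-x(A)$. Let $\mathrm{cl}_i(Y)$ be the largest minimizer of $\varphi_i$ over $Y\cap E_i\subseteq A\subseteq E_i$. The set $F=\mathrm{cl}_i(Y)$ is a flat, and submodular minimization computes it [12]. Minimality gives
$$x(A)\le(1+\varepsilon)\,r_i(A\mid F)\qquad\text{for all }A\subseteq E_i\setminus F. \tag{1}$$

### 2.3 Martingales and online optimization

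We use Doob's theorem in the following form: a supermartingale $(X_t)$ and a bounded stopping time $T$ satisfy $\mathbb E X_T\le\mathbb E X_0$. We also use the standard regret bound for online gradient ascent.

**Theorem 2.4** ([15]). *Let $\mathcal P\subseteq[0,1]^E$ be a down-closed polytope with a polynomial-time separation oracle, and let $G\ge1$. For some $T=\mathrm{poly}(|E|,G,1/\varepsilon)$, a deterministic polynomial-time rule chooses $x^s\in\mathcal P$ from $\gamma^1,\dots,\gamma^{s-1}$ so that*
$$\frac1T\sum_{s=1}^T\gamma^s\cdot(x^s-y)\ge-\varepsilon$$
*for every sequence $\gamma^s\in[-G,G]^E$ and every $y\in\mathcal P$.*

By halving $\varepsilon$ and rounding down, we may take all coordinates of $x^s$ to be multiples of an inverse polynomial.

## 3 A contention resolution scheme for groups

We first treat *banded instances*. Each item has up to $q$ copies, called *elements*, with distinct weights from $\{1,1+\varepsilon,\dots,(1+\varepsilon)^{q-1}\}$. Here $q$ depends only on $\varepsilon$, and we put $B=(1+\varepsilon)^q$. A weight $w_e$ is a guess of the item's marginal value.

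Copies are parallel in every matroid containing their item. Thus the set $E$ of elements carries a $k$-matchoid, and a feasible set uses at most one copy of each item. We are also given a submodular function $g$ on the items with $g(\emptyset)=0$. It is evaluated on elements through their items.

The scheme takes $x\in\mathcal P$ and uses the parameters
$$\tau=k^{-1/22},\qquad p=\tau^4,\qquad\delta=\tau^7,\qquad J=\lceil\tau^{-9}\rceil,\qquad\beta=\tfrac14+4\varepsilon .$$

**Controllers.** The scheme runs $J$ phases, each building a solution from scratch. Only a flat $F_i$ in each matroid is carried between phases, and it always satisfies (1).

At the start of a phase, each $e\in E_i\setminus F_i$ receives a *controller* $C^i_e$, its parallel class in $\mathcal M_i/F_i$. Controllers stay fixed during the phase. Let
$$N(e)=\bigcup_iC^i_e\setminus\{e\},\qquad N[Q]=Q\cup\bigcup_{e\in Q}N(e).$$
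The relation $v\in N(e)$ is symmetric, and (1) gives $x(N(e))\le(1+\varepsilon)k$. Accepting $Q$ *blocks* $N[Q]$.

**The potential.** Put $u=x/k$. We maintain a vector $z$ in which $z_e$ is a non-negative integer multiple of $u_e$. An element is *live* if $z_e>0$. To *kill* it is to set $z_e=0$ for the rest of the phase. Omitting elements with $u_e=0$, define
$$\Phi(z)=2\sum_ew_ez_e-\sum_e\sum_{v\in N(e)}\sqrt{w_ew_v}\,z_ez_v-\varepsilon\sum_e\frac{w_ez_e^2}{u_e},$$
$$\lambda_e(Y)=\varepsilon\frac{z_e}{u_e}+\sum_{v\in N(e)\cap Y}\sqrt{w_v/w_e}\;z_v,\qquad\lambda_e=\lambda_e(E).$$

Call $z$ *stable* if $|\lambda_e-1|\le\varepsilon$ for every live $e$. Changing $z_e$ by $\pm u_e$ changes $\Phi$ by $\pm2w_eu_e(1-\lambda_e)-\varepsilon w_eu_e$. Hence a live element violating stability allows a step that gains more than $\varepsilon w_eu_e$. To *stabilize* $z$ is to repeat such steps.

A coordinate grows only when $\lambda_e<1$, so $z\le 2u/\varepsilon$ always holds. For the points supplied by Theorem 2.4, stabilization therefore takes polynomially many steps.

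**Groups.** A *group* is a nonempty set of at most $L$ live elements of equal weight, where $L$ is the constant in Lemma 3.1. A group $Q$ is *cheap* if killing $N[Q]$ lowers $\Phi$ by at most $\beta w(Q)$. With $S$ the current solution, $Q$ is *admissible* if:

- **(A1)** $S\cup Q$ is feasible, and no item of $Q$ has been offered in this phase;
- **(A2)** $g(Q\mid S)\ge(1-\varepsilon)w(Q)$;
- **(A3)** $\sum_i\nu_i(Q\mid F_i)\le\delta k$;
- **(A4)** $\sum_ix\big(\mathrm{span}_i(F_i\cup Q)\setminus(F_i\cup N[Q])\big)\le\delta k$.

A set of live elements of equal weight is *poor* if, for some $1\le s\le L$, it contains no admissible group of size $s$.

**Lemma 3.1.** *There are constants $L$ and $\xi\in(0,1]$, depending only on $\varepsilon$, and a polynomial-time routine with the following property. Given a stable $z$ and an admissible singleton, it returns either a cheap admissible group, or a live element $e'$ and a poor set $U\subseteq N(e')$ with $x(U)\ge\xi k$.*

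The proof is in Section 6. The scheme records its failures in a *penalty vector* $\ell$.

**Algorithm 1: Contention resolution for groups**

```
 1: F_i ← cl_i(∅) for every i
 2: for each of J phases do
 3:    assign controllers;  S ← ∅;  W ← ∅;  ℓ ← 0;  z ← u
 4:    loop
 5:       kill every live e for which S + e is infeasible
 6:       stabilize z; if nothing is live, end the phase
 7:       take any live e
 8:       if {e} is not admissible:  ℓ_e ← ℓ_e + 1;  kill e;  continue
 9:       run the routine of Lemma 3.1 from {e}
10:       if it returns (e', U):  ℓ ← ℓ + u_{e'}·1_U;  kill e';  continue
11:       offer the returned group Q:
             W ← W ∪ Q;  F_i ← cl_i(F_i ∪ Q) for every i
12:       with probability p accept Q:  S ← S ∪ Q;  kill N[Q]
13: return (S, W, ℓ) from a uniformly random phase
```

**Correctness.** Each iteration ends the phase, kills an element, or offers a new item. So a phase has $\mathcal O(|E|)$ iterations.

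**Fact 3.2.** *The set $S$ is feasible and $g(S)\ge(1-\varepsilon)w(S)$. The set $W$ contains at most one copy of each item, and $\mathbb P[e\in S]=p\,\mathbb P[e\in W]$. Finally, $0\le\ell\le3$.*

*Proof.* The first claims follow from (A1), (A2) and line 12. An element is killed at most once in a phase, so $\ell_v\le1+u(N(v))\le3$. ∎

**Approximation guarantee.** The next two lemmas are proved in Section 4. They say that the scheme succeeds unless $x$ is heavily penalized, and that a good solution is only lightly penalized.

**Lemma 3.3.** *With $\Lambda=4B/(\varepsilon\xi)$, every phase satisfies*
$$\beta k\,w(S)\ge(1-2\varepsilon)\,w\cdot x-\Lambda\,\ell\cdot x-\mathcal O(\delta k|S|).$$

Fix a feasible set $O\subseteq E$ with a linear order. Call $o\in O$ *spoiled* in a phase if the final solution $S$ of that phase satisfies
$$g(o\mid S\cup O_{<o})<(1-\varepsilon)w_o .$$
Let $O_{\rm sp}$ be the set of spoiled elements.

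**Lemma 3.4.** *The output of Algorithm 1 satisfies*
$$\mathbb E\,\ell(O)\le3\,\mathbb E|O_{\rm sp}|+\mathcal O(\tau)\big(x(E)+|O|+k\,\mathbb E|S|\big).$$

## 4 The controller mechanism

In Sections 4.1 and 4.2 we fix a phase and condition on all earlier phases. Let $Q_1,Q_2,\dots$ be its offers and $S$ its final solution. Let $F_i^t$ be the flat after $t$ offers.

Choose a maximal $Q_{t,i}\subseteq Q_t\cap E_i$ with $\nu_i(Q_{t,i}\mid F_i^{t-1})=0$, before the coin for $Q_t$ is tossed. Let $S_i$ be the union of the $Q_{t,i}$ over accepted offers, and put $Z_i=(S\cap E_i)\setminus S_i$. By (A3),
$$\sum_i|Z_i|\le\delta k|S|. \tag{2}$$

### 4.1 Blocking events that the controllers miss

**Lemma 4.1.** *The elements killed in line 5 have total $x$-mass at most $(2L+3)\delta k|S|$.*

*Proof.* Set aside all elements counted in (A4) by accepted offers. Their mass is at most $\delta k|S|$.

Fix $i$. Let $Y$ consist of the other elements killed in line 5 because the current solution spanned them in $\mathcal M_i$. Split $Y$ into layers $Y_0=Y\cap F_i^0$ and $Y_t=Y\cap(F_i^t\setminus F_i^{t-1})$. Put $A_t=Q_{t,i}$ if $Q_t$ was accepted and $A_t=\emptyset$ otherwise. Define
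$$\rho_0=r_i(Y_0),\qquad\rho_t=r_i(Y_t\mid F_i^{t-1}\cup A_t).$$

Let $v\in Y_t$ with $t\ge1$. It was killed after offer $t$, since until then the span of the solution lay in $F_i^{t-1}$. If $Q_t$ was accepted, then $v\notin N[Q_t]$. As $v$ was not set aside, $v\notin\mathrm{span}_i(F_i^{t-1}\cup A_t)$. If $Q_t$ was rejected, the same conclusion holds because $F_i^{t-1}$ is a flat.

Thus $\rho_t\ge1$ for every nonempty layer with $t\ge1$, and (1) gives
$$x(Y_t)\le2(\rho_t+L)\le2(L+1)\rho_t .$$
Also $x(Y_0)\le\rho_0$. Since $S$ spans $Y$, submodularity gives
$$|S_i|+|Z_i|\ge r_i(Y\cup S_i)\ge\rho_0+\sum_{t\ge1}r_i(Y_t\cup A_t\mid F_i^{t-1})=|S_i|+\sum_{t\ge0}\rho_t .$$
Hence $x(Y)\le2(L+1)|Z_i|$. Sum over $i$ and apply (2). ∎

*Proof of Lemma 3.3.* We have $\sqrt{w_ew_v}\le(w_e+w_v)/2$ and $u(N(e))\le1+\varepsilon$. So the potential starts at $\Phi(u)\ge(1-2\varepsilon)\,w\cdot x/k$, and it ends at zero.

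Stabilization raises the potential, and line 12 lowers it by at most $\beta w(S)$ in total. Killing $e$ in any other line costs at most $2w_ez_e\le4Bx_e/(\varepsilon k)$. The mass killed in lines 8 and 10 is at most $\ell\cdot x/\xi$. Lemma 4.1 bounds the mass killed in line 5. ∎

### 4.2 A martingale for sets

**Lemma 4.2.** *For every fixed feasible $A$ and every $i$,*
$$\mathbb E\exp\big((\nu_i(A\mid S_i)-2p|A|)/L\big)\le1 .$$

*Proof.* Put
$$d_t=r_i(A\mid F_i^{t-1})-r_i(A\mid F_i^{t-1}\cup Q_{t,i})=|Q_{t,i}|-r_i(Q_{t,i}\mid F_i^{t-1}\cup A).$$
The second expression shows $0\le d_t\le L$. The first shows $\sum_td_t\le|A|$, because every offer enters the flat whether or not it is accepted.

Let $S'\subseteq F_i^{t-1}$ be the part of $S_i$ built before offer $t$. Accepting the offer raises $\nu_i(A\mid S')$ by
$$r_i(Q_{t,i}\mid S')-r_i(Q_{t,i}\mid S'\cup A)\le d_t .$$
So $\nu_i(A\mid S_i)\le\sum_tI_td_t$, where $I_t$ indicates acceptance.

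The number $d_t$ is determined before $I_t$ is drawn. Conditionally on the past,
$$\mathbb E\,e^{I_td_t/L}=1+p(e^{d_t/L}-1)\le e^{2pd_t/L}.$$
Thus $\exp\big(\sum_{s\le t}(I_s-2p)d_s/L\big)$ is a supermartingale. Apply Doob's theorem at the end of the phase. ∎

At the start of the phase, split each $O\cap N(e)$ into at most $1+|O\cap N(e)|/k$ *blocks* of size at most $k$. Give each such block $T$ the weight $u_T=u_e$. Blocks arising from different elements count as different. Then
$$\sum_{T\ni o}u_T\le2\quad(o\in O),\qquad\sum_Tu_T\le\frac{x(E)+2|O|}{k}. \tag{3}$$
Call $T$ *sound* if $\sum_i\nu_i(T\mid S)^2\le\tau^2k^2/(8L^2)$.

**Lemma 4.3.** *The expected total weight of unsound blocks is $\mathcal O(\tau)(\mathbb E|S|+|O|/k)$.*

*Proof.* Put $\kappa=\tau^3$. Say that $T$ *collapses in $i$* if $\nu_i(T\mid S)\ge\kappa k$.

An unsound block that collapses nowhere has $\sum_i\nu_i(T\mid S)\ge k/(8L^2\tau)$. Lemma 2.2 and (3) give
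$$\sum_Tu_T\sum_i\nu_i(T\mid S)\le2\sum_ir_i(S)\le2k|S|.$$
So these blocks weigh at most $16L^2\tau|S|$.

To count collapses, select each block with probability $\kappa u_T/8$, independently of everything else. For a selected $T$, let $T'$ be $T$ minus all other selected blocks. By (3), $\mathbb E[\,|T\setminus T'|\mid T\text{ selected}]\le\kappa k/4$. Hence $|T\setminus T'|\le\kappa k/2$ with conditional probability at least $1/2$.

Let $c_i$ count the selected blocks with $\nu_i(T'\mid S)\ge\kappa k/2$. Then
$$\mathbb E\,c_i\ge\frac{\kappa}{16}\,\mathbb E\sum_{T\text{ collapses in }i}u_T. \tag{4}$$

Now fix the selection. The sets $T'$ are disjoint, so at most $|O\cap E_i|$ of them meet $E_i$. With $\mathcal A$ ranging over subfamilies of those sets, define
$$H_i=\max_{\mathcal A}\Big(\nu_i\big({\textstyle\bigcup}\mathcal A\mid S_i\big)-3pk|\mathcal A|\Big).$$
Since $|\bigcup\mathcal A|\le k|\mathcal A|$, Lemma 4.2 gives
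$$\mathbb E\,e^{H_i/L}\le\sum_{\mathcal A}e^{-pk|\mathcal A|/L}\le\exp\big(|O\cap E_i|\,e^{-pk/L}\big).$$
By Jensen's inequality, $\mathbb EH_i\le L|O\cap E_i|e^{-pk/L}$.

Apply superadditivity to the sets counted by $c_i$. This gives
$$c_i\,\kappa k/2\le|Z_i|+3pk\,c_i+H_i .$$
As $3p\le\kappa/4$, we get $c_i\le4(|Z_i|+H_i)/(\kappa k)$. By (2) and (4), the expected weight of collapsing blocks is at most
$$\frac{64}{\kappa^2}\Big(\delta\,\mathbb E|S|+L|O|e^{-pk/L}\Big).$$
Finally, $\delta/\kappa^2=\tau$ and $pk=k^{9/11}$. ∎

### 4.3 Combining constraints

*Proof of Lemma 3.4.* For a given phase, let $F_i^*$ be its final flat. Take $D_i$ from Lemma 2.2 for $O$ and $F_i^*$. For $o\in E_i\setminus F_i^*$, let $\widehat C^i_o$ be its parallel class in $\mathcal M_i/F_i^*$. This class contains $C^i_o$ and serves as the controller in the next phase.

Call $o\in O$ *bad* in the phase if any of the following holds, and *good* otherwise:

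1. it is spoiled, or its item was offered in the phase;
2. it lies in more than $\tau\delta k$ of the sets $D_i$;
3. $\sum_{i:\,o\in E_i\setminus F_i^*}x(\widehat C^i_o\setminus C^i_o)>\tau\delta k$.

**Bad elements are rare.** We take expectations for a uniformly random phase. The first condition contributes at most $\mathbb E|O_{\rm sp}|+\mathbb E|S|/p$.

For the second, $\varphi_i(F_i)$ is initially at most zero, and an offer $Q$ raises it by at most $2|Q\cap E_i|$. Also $\varphi_i(F_i)\ge\varepsilon r_i(F_i)$. All phases together offer $J\,\mathbb E|S|/p$ elements in expectation. Hence $\mathbb E\sum_i|D_i|\le2kJ\,\mathbb E|S|/(\varepsilon p)$. The second condition thus contributes $\mathcal O(\tau^{-21})\mathbb E|S|=\mathcal O(\tau k)\mathbb E|S|$.

For the third, the controllers of a fixed pair $(o,i)$ are nested across phases and have mass at most $2$. Their total growth is therefore at most $2$, and this condition contributes at most $2|O|/(J\tau\delta)\le2\tau|O|$. Altogether,
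$$\mathbb E|O_{\rm bad}|\le\mathbb E|O_{\rm sp}|+\mathcal O(\tau)(|O|+k\,\mathbb E|S|). \tag{5}$$

**A poor set contains fewer than $\tau k$ good elements of any sound block.** Suppose a poor set found in line 10 contains a set $A$ of at least $\tau k$ good elements of a sound block $T$. Let $S'\subseteq S$ and $F_i\subseteq F_i^*$ be the solution and flats at that moment. Fix any $1\le s\le L$, and let $Q$ be a uniformly random $s$-subset of $A$. We show that $Q$ is admissible with positive probability, which contradicts poorness.

*(A1).* No item of $A$ has been offered. By line 5, no element of $A$ is a loop of $\mathcal M_i/S'$. Put $y_i=L\,\nu_i(T\mid S)/|A|$, so that soundness gives $\sum_iy_i^2\le1/8$. A fixed $j$-set lies in $Q$ with probability at most $(L/|A|)^j$. Apply Lemma 2.3 to the restriction of $\mathcal M_i/S'$ to $A\cap E_i$:
$$\mathbb P[S'\cup Q\text{ is infeasible}]\le\sum_i\sum_{j\ge2}y_i^{\,j}\le2\sum_iy_i^2\le\tfrac14 .$$

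*(A2).* No item of $Q$ is in $S$, and no element of $Q$ is spoiled. By submodularity,
$$g(Q\mid S')\ge\sum_{o\in Q}g(o\mid S\cup O_{<o})\ge(1-\varepsilon)w(Q).$$

*(A3).* We have $\sum_i\nu_i(Q\mid F_i)\le\sum_i|Q\cap D_i|\le L\tau\delta k\le\delta k$.

*(A4).* At most $L\tau\delta k$ indices have $Q\cap D_i\ne\emptyset$, and by (1) each contributes at most $2L$.

For the other indices, $Q\cap E_i$ lies in $A_i=(A\cap E_i)\setminus D_i$, which is independent in $\mathcal M_i/F_i$. Every $v\in\mathrm{span}_i(F_i\cup A_i)\setminus F_i$ has a unique minimal subset of $A_i$ spanning it in this contraction. The set $F_i\cup Q$ spans $v$ only if $Q$ contains that subset.

If the subset is $\{o\}$ and $v\notin N[Q]$, then $v\in\widehat C^i_o\setminus C^i_o$. Such elements contribute at most $L\tau\delta k$ in total. By (1), the elements with larger subsets contribute in expectation at most
$$\Big(\frac L{|A|}\Big)^2\sum_i2|A_i|\le\frac{2L^2}{\tau}.$$
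So with probability at least $3/4$, the sum in (A4) is at most $(2L^2+L)\tau\delta k+8L^2/\tau\le\delta k$.

Thus $Q$ is admissible with probability at least $1/2$, as required.

**Summing the penalties.** A good live element is admissible as a singleton. Indeed, (A1) holds by line 5, and the estimates for (A2)–(A4) apply without the random term. So line 8 penalizes only bad elements of $O$.

Each element plays the role of $e'$ in line 10 at most once in a phase. Therefore
$$\ell(O)\le3|O_{\rm bad}|+\tau k\sum_Tu_T+k\sum_{T\text{ unsound}}u_T .$$
Now apply (3), (5) and Lemma 4.3. ∎

## 5 Submodular optimization

### 5.1 Finding the fractional solution

**Lemma 5.1.** *For a banded instance, one can compute in polynomial time a random pair $(S,W)$ as in Fact 3.2 such that every ordered feasible $O$ satisfies*
$$(\tfrac14+5\varepsilon)\,k\,\mathbb E\,w(S)\ge(1-5\varepsilon)w(O)-3\Lambda\,\mathbb E\,w(O_{\rm sp}).$$

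*Proof.* Run the rule of Theorem 2.4. In round $s$, apply Algorithm 1 to $x^s$ and report the gain vector $\gamma^s=(1-3\varepsilon)w-\Lambda\ell^s$. Return the pair $(S,W)$ from a uniformly random round.

All weights are at least $1$, and $\tau,\delta\to0$ as $k\to\infty$. Conditionally on $x=x^s$, Lemmas 3.3 and 3.4 therefore give
$$\mathbb E\,\gamma^s\cdot x\le(\beta+\tfrac\varepsilon2)k\,\mathbb E\,w(S)-\varepsilon\,w\cdot x,$$
$$\mathbb E\,\gamma^s\cdot\mathbf 1_O\ge(1-4\varepsilon)w(O)-3\Lambda\,\mathbb E\,w(O_{\rm sp})-\tfrac\varepsilon2k\,\mathbb E\,w(S)-\varepsilon\,w\cdot x .$$
Subtract, average over the rounds, and apply Theorem 2.4 with $y=\mathbf 1_O$. The regret $\varepsilon$ is at most $\varepsilon w(O)$ unless $O$ is empty, in which case the claim is trivial. ∎

### 5.2 The algorithm

*Proof of Theorem 1.1.* Discard items that are infeasible on their own, and put $\Delta=\max_ef(e\mid\emptyset)$. If $\Delta\le0$, the empty set is optimal.

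Otherwise, consider the weights $\Delta(1+\varepsilon)^{-a}$, for integers $a\ge0$, down to $\varepsilon\Delta/(2n)$. Split them into intervals of $m=\lceil\log_{1+\varepsilon}(1/\varepsilon)\rceil$ consecutive values. Delete every $(1/\varepsilon)$-th interval, using a uniformly random offset. The remaining runs of weights are the *bands*. A band has at most $q=m/\varepsilon$ weights, and weights in different bands differ by a factor of at least $1/\varepsilon$.

**Algorithm 2: Submodular maximization**

```
1: S ← ∅;  W ← ∅
2: for each band, from heaviest to lightest, do
3:    contract S in every matroid and delete the other items of W
4:    give each remaining item one copy per weight in the band
5:    apply Lemma 5.1 with g = f(· | S), after rescaling; get (S', W')
6:    S ← S ∪ S';  W ← W ∪ W'
7: return the items of S
```

**Correctness.** The output is feasible, and $f(S\mid\emptyset)\ge(1-\varepsilon)w(S)$. Each item enters $W$ at most once, so it enters $S$ with probability at most $p$. Also $\mathbb E\,w(W)=\mathbb E\,w(S)/p\le k\,\mathbb E\,w(S)$.

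**Approximation guarantee.** Let $O$ be an optimal solution, ordered arbitrarily, and put $V=f(O\mid\emptyset)$. Write $\mu_o(Y)=f(o\mid Y\cup O_{<o})$. Optimality gives $\mu_o(\emptyset)\ge f(o\mid O-o)\ge0$. Consequently $\mu_o(Y)\le\mu_o(\emptyset)$ for every $Y$, including those containing $o$.

Drop the items with $\mu_o(\emptyset)<\varepsilon\Delta/n$. Round the other values $\mu_o(\emptyset)$ down to weights $w_o$, and drop those in deleted intervals. The surviving weight has expectation at least $(1-3\varepsilon)V$.

Consider a band just before it is processed. From the survivors in this band, remove those whose items are in $W$. By Lemma 2.2, removing at most $k|S|$ more makes the rest feasible together with $S$. We apply Lemma 5.1 to what remains, conditionally on the past.

If an element of $S$ or $W$ has weight $\omega$, the largest weights of all later bands sum to at most $2\varepsilon\omega$. So these removals cost, over all bands, an expected weight of at most
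$$2\varepsilon\,\mathbb E[k\,w(S)+w(W)]\le4\varepsilon k\,\mathbb E\,w(S).$$

If $o$ is spoiled in its band, then $\mu_o(S)<(1-\varepsilon)w_o$ for the final $S$. This follows from submodularity if $o\notin S$, and from $\mu_o(S)=0$ otherwise. Put $\Gamma=\mathbb E f(S\mid\emptyset)$. By Lemma 2.1, the expected spoiled weight over all bands is at most
$$\frac1\varepsilon\,\mathbb E\sum_{o\in O}\big(\mu_o(\emptyset)-\mu_o(S)\big)=\frac{f(O)-\mathbb Ef(O\cup S)+\Gamma}{\varepsilon}\le\frac{pf(O)+\Gamma}{\varepsilon}.$$

Summing Lemma 5.1 over the bands yields
$$(\tfrac14+9\varepsilon)k\,\mathbb E\,w(S)\ge(1-8\varepsilon)V-\frac{3\Lambda}{\varepsilon}\big(pf(O)+\Gamma\big).$$
We have $\Gamma\ge(1-\varepsilon)\mathbb E\,w(S)$. For large $k$ we also have $3\Lambda/\varepsilon\le\varepsilon k$ and $3\Lambda p/\varepsilon\le\varepsilon$. Since $f(\emptyset)\ge0$, it follows that
$$(\tfrac14+11\varepsilon)\,k\,\mathbb Ef(S)\ge(1-9\varepsilon)f(O).$$
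Rescaling $\varepsilon$ gives the stated ratio. The numbers of bands, rounds, phases and iterations are polynomial in $n$ and $k$, as is the cost of each iteration. ∎

## 6 The group search routine

This section adapts the descent of [10]. We charge a conflict by the geometric mean of its two weights, which makes the weight ratios along the descent telescope.

*Proof of Lemma 3.1.* Put
$$R=\lceil2\sqrt B/\varepsilon\rceil,\quad h=\lceil\log_{1+\varepsilon}(16B)\rceil,\quad L=R^h,\quad\zeta=\frac{\varepsilon^2}{16qB},\quad\xi=\frac{\varepsilon\zeta}2 .$$
For a group $P$ whose elements have weight $\omega$, define its *spread*
$$\sigma(P)=\frac1{|P|}\sum_{v\in N[P]}\sqrt{w_v/\omega}\;z_v .$$
Stability and $z_e\le2/(\varepsilon k)$ imply $\sigma(P)\le2$.

Start with the given singleton. If the current admissible group $P$ is cheap, return it. Otherwise proceed as follows.

**Choosing a piece.** Killing $N[P]$ lowers $\Phi$ by exactly
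$$\sum_{v\in N[P]}w_vz_v\big(2(1-\lambda_v)+\lambda_v(N[P])\big).$$
For a live $v\in N[P]$, let $a_v$ be $\lambda_v(N[P])+2\varepsilon$ rounded up to a multiple of $\varepsilon$. These numbers lie in $(0,2]$ and take at most $2/\varepsilon$ values. Since $z$ is stable and $P$ is not cheap,
$$\sum_{v\in N[P]}w_vz_va_v>\beta\omega|P| .$$

For each $e'\in P$, partition the live part of $N(e')$ into *pieces* according to the pair $(w_v,a_v)$. There are at most $2q|P|/\varepsilon$ pieces. Those with $z$-mass below $\zeta$ contribute at most $\varepsilon|P|/4$ to the last sum. The elements of $P$ contribute at most $\varepsilon\omega|P|/4$ for large $k$.

The union of the remaining pieces therefore contributes more than $(1+14\varepsilon)\omega|P|/4$. Comparing with the definition of $\sigma(P)$, some piece $U\subseteq N(e')$ with parameters $(\omega',a)$ satisfies $z(U)\ge\zeta$ and
$$a\,\sqrt{\omega'/\omega}\;\sigma(P)>\frac{1+14\varepsilon}{4}. \tag{6}$$
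Since $z\le2x/(\varepsilon k)$, we have $x(U)\ge\xi k$.

Search $U$ exhaustively for an admissible group $Q$ of size $R|P|$. If there is none, return $(e',U)$. Otherwise continue with $Q$ in place of $P$.

**Progress.** Split $N[Q]$ into its parts inside and outside $N[P]$. This gives
$$\sigma(Q)\le\frac{\sqrt{\omega/\omega'}\,\sigma(P)}{R}+\max_{v\in Q}\big(\lambda_v-\lambda_v(N[P])\big)\le\varepsilon+(1+\varepsilon)-(a-3\varepsilon).$$
Hence $a\,\sigma(Q)\le a(1+5\varepsilon-a)\le(1+11\varepsilon)/4$. Together with (6),
$$\frac{\sigma(Q)}{\sqrt{\omega'}}<\frac{1+11\varepsilon}{1+14\varepsilon}\cdot\frac{\sigma(P)}{\sqrt\omega}\le\frac1{1+\varepsilon}\cdot\frac{\sigma(P)}{\sqrt\omega}.$$

The quantity $\sigma(P)/\sqrt\omega$ starts at no more than $2$. By (6), it exceeds $1/(8B)$ whenever $P$ is not cheap. So the routine stops after at most $h$ steps. Every group has size at most $L$, and the search examines $|E|^{\mathcal O(L)}$ sets. ∎

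## 7 Claw-free graphs

*Proof of Theorem 1.3.* Make the copies of each vertex a clique, joined to all copies of its neighbors. The resulting graph is still $K_{1,k+1}$-free. Let $N(e)$ be the neighborhood in this graph, and use
$$\mathcal P=\{x\in[0,1]^E:\ x(N(e))\le k\text{ for all }e\}.$$
This polytope contains the indicator vector of every independent set.

Run Algorithm 1 without the flats and without conditions (A3) and (A4). Lemma 3.1 is unchanged. Line 5 kills nothing, so Lemma 3.3 holds.

Any group of elements of $O$ that are neither spoiled nor offered is now admissible. A poor set thus contains fewer than $L$ such elements, and
$$\ell(O)\le3(|O_{\rm sp}|+|W|)+L\,x(E)/k .$$
This implies Lemma 3.4.

In Algorithm 2, replace contraction by deletion of the closed neighborhood of $S$. This removes at most $k|S|$ vertices of the optimum, so Section 5 applies as written. ∎

## References

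[1] M. Adamczyk and M. Włodarczyk. Random order contention resolution schemes. FOCS 2018.

[2] M. Adamczyk, S. Arndt, B. Moseley, K. Pruhs and M. Zlatin. Matroid contention resolution with concentration. arXiv:2607.09268, 2026.

[3] N. Buchbinder, M. Feldman, J. Naor and R. Schwartz. Submodular maximization with cardinality constraints. SODA 2014.

[4] C. Chekuri, J. Vondrák and R. Zenklusen. Submodular function maximization via the multilinear relaxation and contention resolution schemes. STOC 2011.

[5] M. Feldman, C. Harshaw and A. Karbasi. Greed is good: near-optimal submodular maximization via greedy optimization. COLT 2017.

[6] M. Feldman, J. Naor, R. Schwartz and J. Ward. Improved approximations for $k$-exchange systems. ESA 2011.

[7] M. Feldman, O. Svensson and R. Zenklusen. Online contention resolution schemes. SODA 2016.

[8] M. Feldman and J. Ward. Submodular maximization over a matroid $k$-intersection: multiplicative improvement over greedy. 2026.

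[9] M. L. Fisher, G. L. Nemhauser and L. A. Wolsey. An analysis of approximations for maximizing submodular set functions II. Mathematical Programming Study 8, 1978.

[10] M. Hajiaghayi and D. Mittal. Settling the approximability of $k$-set packing, $k$-dimensional matching, and $k$-matroid intersection. arXiv:2612.07662, 2026.

[11] J. Lee, M. Sviridenko and J. Vondrák. Submodular maximization over multiple matroids via generalized exchange properties. Mathematics of Operations Research 35, 2010.

[12] A. Schrijver. *Combinatorial Optimization: Polyhedra and Efficiency.* Springer, 2003.

[13] N. Singer and T. Thiery. To appear in SODA 2027; result as stated in [10, Section 1].

[14] J. Ward. A $(k+3)/2$-approximation algorithm for monotone submodular $k$-set packing and general $k$-exchange systems. STACS 2012.

[15] M. Zinkevich. Online convex programming and generalized infinitesimal gradient ascent. ICML 2003.
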